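# A sharp bound for the number of nodes of a hypersurface in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the nodal hypersurfaces of large degree $d$ in $\mathbb P^n$, $n\ge 4$, whose number of nodes is close to the polar bound. They occur only when $d-1$ is a power of the characteristic, and they come from quadratic forms over finite fields. We deduce that a nodal hypersurface of large degree has at most $\frac12\big((d-1)^n+(d-1)^{\lfloor n/2\rfloor}\big)$ nodes, and we determine all cases of equality. In characteristic $2$ we assume that $n$ is even.

*Keywords:* nodal hypersurface, dual variety, Gauss map, Frobenius morphism, quadratic form.

## 1 Introduction

### Hypersurfaces with many nodes

A hypersurface in $\mathbb P^n$ over an algebraically closed field is *nodal* if all its singular points are ordinary double points. It is a classical problem to find the largest number $\mu_n(d)$ of nodes on a nodal hypersurface of degree $d$; see [vS20] for its history.

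Over $\mathbb C$ there are upper bounds due to Bruce [Br81], Varchenko [Va83] and, for surfaces, Miyaoka [Mi84]. Exact values are scarce. Varchenko's bound is attained by Kalker's cubics in every dimension, and by the Burkhardt quartic threefold with its $45$ nodes [dJSV90]. A summary of lower bounds can be found in [SLS09].

The proofs of these upper bounds use complex topology or Hodge theory. In characteristic $p>0$ one still has the *polar bound*, obtained by intersecting the hypersurface with $n-1$ of its polars. Writing $e=d-1$, it reads
$$\mu_n(d)\ \le\ \tfrac12\,d\,e^{n-1}\ =\ \tfrac12e^n+\tfrac12e^{n-1}.$$
Catanese [Ca21] takes up the problem for surfaces over an arbitrary field, and Catanese and Schütt [CS21] show that the maximum for quartic surfaces in characteristic $2$ is $14$. For $n\ge4$ and large $d$ we know of no published exact value in any characteristic, and of no published improvement of the polar bound that is valid in all characteristics.

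### Outline

We fix $n\ge4$ and assume that $n$ is even if $p=2$. Our main result (Theorem 6.7) provides a constant $K_n$, independent of the field, with the following property. If a nodal hypersurface of degree $e+1\ge 2$ has
$$N\ >\ \tfrac12e^n-\tfrac14e^{n-1}+K_n\,e^{n-2}$$
nodes, then $e$ is a power $q$ of the characteristic, and the hypersurface is one of two explicit ones (Construction 3.3). For odd $q$ these are given by
$$\sum_{i=0}^n a_ix_i^{q+1}\ =\ \Big(\sum_{i=0}^n a_ix_i^2\Big)^{(q+1)/2},\qquad a_i\in\mathbb F_q^\times,$$
and they are distinguished by the class of $\prod a_i$ modulo squares. For all $d\ge d_0(n)$ it follows that
$$\mu_n(d)\ \le\ \tfrac12\big((d-1)^n+(d-1)^{\lfloor n/2\rfloor}\big).$$
Equality holds exactly when $d-1$ is a power of the characteristic, and the extremal hypersurface is then unique (Corollary 6.8). For instance, $\mu_4(q+1)=q^2(q^2+1)/2$ for every large power $q$ of the characteristic.

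A hypersurface with about $e^n/2$ nodes has small class. Counting dimensions then gives a polynomial relation of degree $o(e)$ between a point and its tangent hyperplane (Lemma 4.5). Above each node, this relation vanishes on a quadric, the dual of the tangent cone. We recover these quadrics from jets of bounded order and interpolate them. The result is a relation that is *quadratic* in the tangent hyperplane (Corollary 4.7).

In Section 5 we show that the degree $a$ of the coefficients of this relation controls the number of nodes (Theorem 5.3):
$$N\ =\ \tfrac12e^n-\tfrac a4\,e^{n-1}+O(e^{n-2}).$$
So $a=0$ in the range of the main theorem, which means that the dual variety is a quadric. The equation $F$ of the hypersurface then satisfies a first-order differential equation $Q(\nabla F)=cF$. We find its nodal solutions in Section 6, where the Frobenius morphism appears.

### Related and future work

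The extremal hypersurfaces are higher-dimensional versions of the plane curves of Ballico and Hefez [BH91]. Their equations extend those given for $n=2$ by Hoang and Shimada [HS14, Proposition 1.4], who credit the case $p=2$ to Fukasawa. Our contribution is the upper bound and the classification.

Bounding the number of singular points through the degree of the Gauss map is classical, and is also the starting point of [CS21]. Constructing an auxiliary polynomial by counting parameters and then examining its differential invariants is familiar from incidence geometry [GK15]. Section 6 is close in spirit to the rigidity of self-maps of quadrics proved by Paranjape and Srinivas [PS89], although we do not use their results.

We have not computed $d_0(n)$, and we do not treat singularities other than nodes. For $n=4$ and $d=3,4$ our formula gives $10$ and $45$, which are the maxima over $\mathbb C$. We do not know whether the bound holds in all degrees when $n$ is even.

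## 2 Conventions

### 2.1 Algebraic geometry

The field $k$ is algebraically closed of characteristic $p\ge0$. The integer $n$ is at least $4$, and is even if $p=2$. We put $V=k^{n+1}$ and $S=k[x_0,\dots,x_n]$, and write $\mathbb P^n$ for the space of lines in $V$. The dual space $V^*$ has basis $\varepsilon_0,\dots,\varepsilon_n$ and coordinates $\xi_0,\dots,\xi_n$. A point $x\in\mathbb P^n$ defines a hyperplane $x^\perp\subset V^*$. Zero schemes are denoted by $Z(\cdots)$.

A *node* of a hypersurface is a singular point at which the Hessian matrix of a local equation is invertible. We use the following standard facts.

* **Bézout.** For forms $G_1,\dots,G_n\in S$, the lengths of the isolated points of $Z(G_1,\dots,G_n)$ add up to at most $\prod\deg G_i$ [Fu98, Theorem 12.3].
* **Bertini.** Let $\gamma$ be a morphism from an irreducible variety to a projective space. The preimage of a general linear subspace of codimension less than $\dim\operatorname{im}\gamma$ is irreducible [Jo83, Theorem 6.10].
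* If $C\subset\mathbb P^n$ is a complete intersection curve, then $S_t\to H^0(C,\mathcal O(t))$ is surjective. Its kernel is the degree $t$ part of the ideal generated by the equations of $C$ [Ha77, Exercise III.5.5].
* The degree of an integral projective variety is larger than its codimension in its linear span.

### 2.2 Quadratic forms and Frobenius

The polar form of a quadratic form $\Psi$ is $\langle a,b\rangle=\Psi(a+b)-\Psi(a)-\Psi(b)$. We call $\Psi$ *nondegenerate* if its polar form is. Over a finite field there are two isometry classes of nondegenerate forms in each positive dimension, the dimension being even in characteristic $2$.

A *power of $p$* means $q=p^m$ with $p>0$ and $m\ge1$. We write $v^{[q]}$ for the vector whose entries are the $q$-th powers of those of $v$. By Lang's theorem [La56], a bijective $q$-semilinear endomorphism of a finite-dimensional $k$-vector space has a basis of fixed vectors.

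## 3 Nodal hypersurfaces

This section collects the projective geometry used later and describes the extremal examples.

### 3.1 The Gauss map

**Notation 3.1.** Let $X=Z(F)\subset\mathbb P^n$ be a nodal hypersurface of degree $d=e+1\ge2$. It is integral, since its singularities are isolated. Let $\Sigma$ be its set of nodes, $N=|\Sigma|$, and $I\subset S$ the ideal of $\Sigma$. We put $u_i=\partial_iF$ and $\nabla F=\sum u_i\varepsilon_i$.

Let $\pi:\tilde X\to X$ be the blow-up of $\Sigma$. It is smooth, and its exceptional divisor $E=\sum_{\nu\in\Sigma}E_\nu$ is a disjoint union of smooth quadrics of dimension $n-2$. With $H$ the hyperplane class, we set
$$L=eH-E,\qquad r=L^{n-1}.$$
Elements of $I_e$, such as the $u_i$, are regarded as sections of $L$.

**Lemma 3.2.**

1. *The $u_i$ generate $L$. The resulting morphism $\gamma:\tilde X\to\mathbb P(V^*)$ embeds $E_\nu$ in $\mathbb P(\nu^\perp)$ as the zero set of a nondegenerate quadratic form.*
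2. *We have $H^iL^{n-1-i}=de^{n-1-i}$ for $i\ge1$, $\ EL^{n-2}=2N$, and $r=de^{n-1}-2N\ge0$.*
3. *If $N\ge2$, then $\gamma(\tilde X)$ is a hypersurface and is not a hyperplane.*

*Proof.* At a node, the linear parts of the partial derivatives of an affine equation form a basis of the cotangent space. This gives (1). Part (2) follows from $H|_E=0$ and $\mathcal O(-E)|_{E_\nu}=\mathcal O(1)$. For (3), the irreducible variety $\gamma(\tilde X)$ contains two quadrics of dimension $n-2$ that span different hyperplanes. ∎

### 3.2 Examples

**Construction 3.3.** Let $q=p^m$. If $p$ is odd, let $\Psi$ be a nondegenerate quadratic form over $\mathbb F_q$ in $x=(x_0,\dots,x_n)$, and put
$$F_\Psi=\langle x,x^{[q]}\rangle-2\,\Psi(x)^{(q+1)/2}.$$
If $p=2$, let $\Psi$ be a nondegenerate quadratic form over $\mathbb F_q$ in $x'=(x_1,\dots,x_n)$, and put
$$F_\Psi=\langle x',x'^{[q]}\rangle+\sum_{i=0}^{m-1}\Psi(x')^{2^i}x_0^{\,q+1-2^{i+1}}.$$

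**Proposition 3.4.** *The hypersurface $Z(F_\Psi)$ is nodal of degree $q+1$. It has $\frac12(q^n\pm q^{\lfloor n/2\rfloor})$ nodes, and the two isometry classes of $\Psi$ give the two signs.*

We denote these two hypersurfaces by $X_q^\pm$.

*Proof.* Let $p$ be odd. Then $\mathrm dF_\Psi=\langle \mathrm dx,\ x^{[q]}-\Psi^{(q-1)/2}x\rangle$. At a singular point we therefore have $\Psi\ne0$, and we may scale so that $\Psi(x)=1$. The singular points thus correspond to the pairs $\pm x\in\mathbb F_q^{n+1}$ with $\Psi(x)=1$. At such a point, the derivative of $x^{[q]}-\Psi^{(q-1)/2}x$ is $a\mapsto-a+\frac12\langle x,a\rangle x$. Its kernel is $kx$, so the point is a node. The equation $\Psi=1$ has $q^n\pm q^{\lfloor n/2\rfloor}$ solutions, with sign determined by the discriminant [LN97, Theorems 6.26 and 6.27].

Let $p=2$. The differential of $F_\Psi$ in the variables $x'$ is $\langle \mathrm dx',\ x'^{[q]}+x_0^{q-1}x'\rangle$. So a singular point has the form $(1,x')$ with $x'\in\mathbb F_q^n$. There the Hessian is the polar form of $\Psi$, and $F_\Psi=\operatorname{Tr}_{\mathbb F_q/\mathbb F_2}\Psi(x')$. This trace vanishes at $\frac12(q^n\pm q^{n/2})$ points, by [LN97, Theorem 6.32]. ∎

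### 3.3 Polar curves

From now on we assume that $N\ge2$.

**Definition 3.5.** A *polar curve* is the preimage $\tilde C\subset\tilde X$ under $\gamma$ of a general plane in $\mathbb P(V^*)$. We choose general coordinates in which this plane is $\xi_3=\dots=\xi_n=0$, and put $C=Z(F,u_3,\dots,u_n)\subset\mathbb P^n$.

**Lemma 3.6.** *The schemes $C$ and $\tilde C$ are integral curves, with $H\tilde C=de^{n-2}$ and $L\tilde C=r$. Each $\nu\in\Sigma$ is an ordinary double point of $C$. The map $\tilde C\to C$ normalizes these points and is an isomorphism elsewhere.*

We write $\nu_+,\nu_-$ for the two points above $\nu$. In positive characteristic $\tilde C$ need not be smooth.

*Proof.* By Bertini and Lemma 3.2(3), $\tilde C$ is an irreducible curve. A general line in $\mathbb P(\nu^\perp)$ meets $\gamma(E_\nu)$ transversally in two points. Hence $\tilde C$ meets $E_\nu$ transversally in two smooth points. Being a local complete intersection, it is therefore reduced. Near $\nu$, the forms $u_3,\dots,u_n$ define a smooth surface, on which the tangent cone of $C$ consists of two distinct lines. The remaining claims follow. ∎

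**Lemma 3.7.** *Let $A,B\in S$ be coprime forms of degree less than $e$. Their common zero scheme on $\tilde C$ has length at most $2\deg A\,\deg B\ d^{\,n-2}$.*

*Proof.* No nonzero form of degree less than $e$ vanishes on $C$, so $C\cap Z(A,B)$ is finite. The curve $C$ is cut out by forms of degree $d$. Hence $n-2$ general such forms meet $Z(A,B)$ in a finite scheme containing $C\cap Z(A,B)$. Its length is $\deg A\,\deg B\ d^{n-2}$. The factor $2$ appears because $\pi_*\mathcal O_{\tilde C}$ is locally generated by two elements. ∎

The next lemma interpolates data given at the nodes by forms of low degree.

**Lemma 3.8.** *Let a line $\ell_\nu\subset k^h$ be given for each node $\nu$. Let $\sigma=(\sigma_1,\dots,\sigma_h)\neq0$ be a vector of sections of a line bundle of degree $\delta$ on $\tilde C$, with $\sigma(\nu_\pm)\in\ell_\nu$ for all $\nu$. If $\binom{a+n}{n}>3\delta$, there is a nonzero $A\in (S_a)^h$ with $A(\nu)\in\ell_\nu$ for all $\nu$.*

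*Proof.* Say $\sigma_1\ne0$. To the divisor of $\sigma_1$, add $\nu_++\nu_-$ for each node $\nu$ such that $\sigma_1$ vanishes at $\nu_+$ or at $\nu_-$. The resulting Cartier divisor has degree at most $3\delta$, so some nonzero $A_1\in S_a$ vanishes on it.

Each $A_1\sigma_i/\sigma_1$ is then a regular section of $aH$ on $\tilde C$. Its values at $\nu_+$ and $\nu_-$ agree: both are zero at the nodes just considered, and at the other nodes this follows from the hypothesis. So it descends to $C$, and is the restriction of a form $A_i\in S_a$. The vector $(A_1,\dots,A_h)$ has the required property. ∎

## 4 Relations of small degree

We now specialize to hypersurfaces near the polar bound and construct relations among their partial derivatives.

**Convention 4.1.** We fix $\lambda>0$ and assume that $r\le\lambda e^{n-1}$, so that $2N=e^n+O(e^{n-1})$. Implied constants depend only on $n$ and $\lambda$, and $e$ is assumed to be large in terms of $n$ and $\lambda$. A degree or a bidegree is *small* if it is $O(e^{1-1/n^2})$. This convention is in force until the end of Section 6.3.

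**Notation 4.2.** Let $\mathcal T=(V\otimes\mathcal O)/\mathcal O(-1)$ on $\mathbb P^n$. A section $M$ of $(\operatorname{Sym}^j\mathcal T)(a)$ is a family of forms $M_x$ of degree $j$ on the hyperplanes $x^\perp$. Equivalently, it is a polynomial of bidegree $(a,j)$ in $(x,\xi)$, taken modulo $\sum x_i\xi_i$. By Euler's identity it defines a section $M(\nabla F)$ of $aH+jL$ on $\tilde X$.

Where $x_0\neq0$, the covectors $\theta_i=x_0\varepsilon_i-x_i\varepsilon_0$, for $1\le i\le n$, form a basis of $x^\perp$. On $X$ we have $x_0\nabla F=\sum_{i\ge1}u_i\theta_i$.

### 4.1 Existence

**Lemma 4.3.** *Let $t,b,a$ be small.*

1. *A section of $tH+bL$ that vanishes on $E$ is zero.*
2. *For $j\le2$, a section of $(\operatorname{Sym}^j\mathcal T)(a)$ that vanishes at every node is zero.*
3. *A section $A$ of $\mathcal T(a)$ with $A(\nabla F)=0$ is zero.*

*Proof.* The class $L$ is nef, and $(tH+bL-E)L^{n-2}=tde^{n-2}+br-2N<0$. This proves (1).

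In particular, a form of small degree that vanishes on $\Sigma$ vanishes on $X$, and so is zero. Applying this to the coefficients with respect to the $\theta_i$ gives (2).

In (3), the linear form $A_\nu$ vanishes on $\gamma(E_\nu)$, which spans $\nu^\perp$. So (2) applies. ∎

**Definition 4.4.** Let $g=(g_1,\dots,g_m)$ be a tuple of elements of $I_e$. A *relation* for $g$ is a nonzero bihomogeneous polynomial $P(x;\xi_1,\dots,\xi_m)$ such that $P(x,g)=0$ on $\tilde X$.

**Lemma 4.5.** *Every tuple $g=(g_1,\dots,g_n)$ in $I_e$ has a relation $P$ of bidegree $O(e^{1-1/n})$ such that $(\partial P/\partial\xi_i)(x,g)$ is a nonzero section on $\tilde X$ for some $i$.*

*Proof.* For $t\ge1$, the linear system $|t(H+L)|$ defines a generically finite morphism. Comparing the degree of its image with its codimension gives
$$h^0\big(\tilde X,t(H+L)\big)\ \le\ t^{n-1}(H+L)^{n-1}+n\ =\ O(t^{n-1}e^{n-1}).$$
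There are at least $t^{2n-1}/(n!\,(n-1)!)$ monomials of bidegree $(t,t)$. So there is a relation with $t=O(e^{1-1/n})$.

Let $P$ be a relation of least total degree. No partial derivative of $P$ is a relation, so it suffices to show that some $\partial P/\partial\xi_i$ is a nonzero polynomial.

Suppose not. Then $P$ involves the $\xi_i$ only through their $p$-th powers, and not at all if $p=0$. By minimality $P$ is not a $p$-th power, and it is not constant. Hence some $P_j=\partial P/\partial x_j$ is nonzero, and $P_j(x,g)\ne0$ on $\tilde X$. By Lemma 4.3(1), this section is nonzero on some $E_\nu$.

Write $P(x,g(x))=FR$ in $S$. Differentiating gives $P_i(x,g)\equiv Ru_i \pmod F$ for $0\le i\le n$. So the vectors $(P_i(x,g))_i$ and $(u_i)_i$ are proportional on $\tilde X$. The restriction of $\gamma$ to $E_\nu$ is therefore given by the sections $P_i(\nu,g)$. These are $p$-th powers, or constants if $p=0$. This is impossible, because $\gamma|_{E_\nu}$ is an embedding. ∎

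### 4.2 Osculation

The relations of Lemma 4.5 have unbounded degree in $\xi$. We now bring this degree down to at most $2$.

**Proposition 4.6.**

1. *The tuple $(u_1,\dots,u_n)$ has a relation of bidegree $(a,2)$ with $a$ small.*
2. *For every $G\in I_e$, the tuple $(u_1,\dots,u_n,G)$ has a relation of bidegree $(a,1)$ with $a$ small.*

*Here the coordinates are chosen so that $x_0$ vanishes at no node.*

*Proof.* Denote the tuple by $g=(g_1,\dots,g_m)$. Put $j=2$ in case (1) and $j=1$ in case (2). The sections $u_1,\dots,u_n$ restrict to a basis of $H^0(E_\nu,L)$. So $g$ embeds $E_\nu$ in $\mathbb P^{m-1}$ with codimension $\rho=m-n+1$, and the forms of degree $j$ that vanish on $g(E_\nu)$ make up a line $\ell_\nu$. Let $h$ be the dimension of the space of all forms of degree $j$ in $m$ variables.

*Step 1: independent relations.* We construct relations $P_1,\dots,P_\rho$ for $g$, of bidegree $O(e^{1-1/n})$, and a $\rho\times\rho$ minor $J$ of $(\partial P_\alpha/\partial\xi_i)$ with $J(x,g)\ne0$.

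Take for $P_1$ a relation for $(u_1,\dots,u_n)$ as in Lemma 4.5, with $(\partial P_1/\partial \xi_i)(x,g)\ne0$. This suffices in case (1). In case (2), apply Lemma 4.5 also to the $n$ entries of $g$ other than $g_i$. We get a relation $P_2$ not involving $\xi_i$, with $(\partial P_2/\partial\xi_l)(x,g)\ne0$ for some $l$. The minor in columns $i,l$ is, up to sign, the product of these two derivatives.

By Lemma 4.3(1), $J(x,g)$ is nonzero at some point of $E$.

*Step 2: jets.* Write $\xi=(\xi',\xi'')$, where $\xi''$ consists of the $\rho$ variables indexing the columns of $J$. Let $\tau$ be a set of $n-1$ new variables. By the formal implicit function theorem, the equations
$$P_\alpha(x,\xi'+\tau,\xi''+\psi)=P_\alpha(x,\xi),\qquad 1\le\alpha\le\rho,$$
have a unique solution $\psi\in k[x,\xi,J^{-1}][[\tau]]^\rho$ without constant term. Solving order by order shows that the coefficient of $\tau^\mu$ has as denominator a power of $J$ bounded in terms of $|\mu|$. By uniqueness, this coefficient is bihomogeneous of bidegree $(0,1-|\mu|)$.

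To a form $R(\xi)$ of degree $j$, associate the coefficients of $\tau^\mu$, $|\mu|\le4$, in $R(\xi'+\tau,\xi''+\psi)$. After multiplication by a bounded power of $J$, this linear map is given by a matrix $\Omega(x,\xi)$ with $h$ columns. The entries of each row are polynomials of a common bidegree, which is $O(e^{1-1/n})$.

Let $y\in E_\nu$ be a point where $J\ne0$. The zero scheme of the $P_\alpha(\nu,\cdot)$ in $\mathbb A^m$ is smooth of dimension $n-1$ at $g(y)$. It contains the affine cone over $g(E_\nu)$, which has the same dimension, so the two agree near $g(y)$. A form in the kernel of $\Omega(y)$ therefore restricts to a section on $E_\nu$ that vanishes to order at least $5$ at $y$. A nonzero section of $\mathcal O(j)$ on the quadric $E_\nu$ has a divisor of degree at most $4$, and so has multiplicity at most $4$ at $y$. Hence $\ker\Omega(y)=\ell_\nu$.

*Step 3: interpolation.* Choose $h-1$ rows of $\Omega$ that are independent at one such point. Let $\sigma$ be $J$ times the vector of signed maximal minors of these rows, evaluated at $(x,g)$. It is a nonzero vector of sections of some $tH+bL$, with $t,b=O(e^{1-1/n})$. By Step 2, $\sigma(y)\in\ell_\nu$ for every $\nu$ and every $y\in E_\nu$.

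Choose a polar curve on which $\sigma$ is nonzero. The degree of $tH+bL$ on it is $O(e^{n-1/n})$. Lemma 3.8 gives a nonzero polynomial $A(x,\xi)$ of bidegree $(a,j)$, with $a=O(e^{1-1/n^2})$, such that $A(\nu,\cdot)\in\ell_\nu$ for all $\nu$. Then $A(x,g)$ vanishes on $E$, so $A$ is a relation by Lemma 4.3(1). ∎

**Corollary 4.7.** *There are a small integer $a\ge0$ and a section $M$ of $(\operatorname{Sym}^2\mathcal T)(a)$ such that $M(\nabla F)=0$ and the zero set of $M$ in $\mathbb P^n$ has codimension at least $2$.*

*Proof.* The relation of Proposition 4.6(1) does not involve $\xi_0$, so it is nonzero modulo $\sum x_i\xi_i$. Divide the corresponding section by the equation of the divisorial part of its zero scheme. That equation has small degree, so it does not vanish on $X$. ∎

## 5 The dual variety

We fix $M$ and $a$ as in Corollary 4.7. We first express $r$ in terms of $a$, and then study the case $a=0$.

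### 5.1 The number of nodes

**Notation 5.1.** Put $w=a+2$ and
$$M'(\xi_1,\dots,\xi_n)=M\Big(\sum_i\xi_i\theta_i\Big)=\sum_{i\le j}M_{ij}\,\xi_i\xi_j,\qquad M_{ij}\in S_w.$$
Then $M'(u_1,\dots,u_n)=0$ on $\tilde X$. Let $D$ be the largest divisor on $\tilde X$ contained in the divisors of all the $M_{ij}$. We write $\bar M_{ij}$ for the corresponding sections of $wH-D$, and $\bar M'=\sum\bar M_{ij}\xi_i\xi_j$.

**Lemma 5.2.** *For general coordinates the following hold.*

1. *The sections $u_1,u_2$ have no common zero on $\tilde C$.*
2. *The curve $\tilde C$ is not contained in $D$, and $D\tilde C\le2w^2d^{n-2}$.*
3. *At a general point of $\tilde C$, the form $M'(\xi_1,\xi_2,\xi_3,0,\dots,0)$ defines a smooth conic that meets the line $\xi_3=0$ in two distinct points.*
4. *The sections $\bar M_{11},\bar M_{12},\bar M_{22}$ have no common zero on $\tilde C$.*

*Proof.* For general $x_0$, the point $[\varepsilon_0]$ is not in $\gamma(\tilde X)$. Then $u=(u_1:\dots:u_n)$ is a morphism $\tilde X\to\mathbb P^{n-1}$, and $\tilde C$ is the preimage of a general line. This gives (1).

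By Corollary 4.7, the only possible common irreducible factor of the $M_{ij}$ is $x_0$. On the hyperplane $x_0=0$ we have $M_{ii}=x_i^2M_x(\varepsilon_0)$, which is nonzero for general $x_0$. So two general linear combinations of the $M_{ij}$ are coprime, and (2) follows from Lemma 3.7.

By Lemma 4.3(2) there is a node $\nu$ with $M_\nu\ne0$. Then $M_\nu$ is an equation of the smooth quadric $\gamma(E_\nu)$. For general coordinates, the open condition in (3) holds at the point $\nu$ of the irreducible curve $C$. This proves (3).

For (4), consider the pairs $(y,\ell)$, where $y\in\tilde X$ and $\ell\subset\mathbb P^{n-1}$ is a line through $u(y)$. They form a variety of dimension $2n-3$. We claim that the pairs with $\bar M'_y|_\ell=0$ have codimension at least $2$.

* On the dense open set where $\bar M'_y$ defines a smooth quadric, the condition on $\ell$ has codimension $2$.
* At the remaining points with $\bar M'_y\neq0$, it has codimension at least $1$.
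* The points with $\bar M'_y=0$ have codimension at least $2$, by the definition of $D$.

This proves the claim. The Grassmannian of lines has dimension $2n-4$, so a general line occurs in no such pair. ∎

**Theorem 5.3.** *We have $a=O(1)$ and $r=(1+\frac a2)e^{n-1}+O(e^{n-2})$. Equivalently,*
$$N=\tfrac12e^n-\tfrac a4\,e^{n-1}+O(e^{n-2}).$$

*Proof.* We may change coordinates so that $u_2$ becomes $u_2-tu_1$ and $M_{11}$ becomes $M_{11}+tM_{12}+t^2M_{22}$, for a general $t\in k$. This does not change $\tilde C$. By Lemma 5.2, all zeros of $u_2$ and of $\bar M_{11}$ on $\tilde C$ are then smooth points of $\tilde C$, lie outside $D\cup E$, and satisfy the condition of Lemma 5.2(3). Put $W=M_{11}$. On $\tilde C$ we have
$$Wu_1^2+u_2\,(M_{12}u_1+M_{22}u_2)=0.$$

Let $y$ be a zero of $\bar M_{11}$. Then $M_{12}(y)\ne0$, so exactly one of $u_2$ and $M_{12}u_1+M_{22}u_2$ vanishes at $y$. We say accordingly that $y$ has *type 1* or *type 2*. Let $r_i$ be the sum of $\operatorname{ord}_yW$ over the points of type $i$. Every zero of $u_2$ is a point of type 1, and there $\operatorname{ord}_yW=\operatorname{ord}_yu_2$. Hence
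$$r_1=r,\qquad r_1+r_2=(wH-D)\tilde C\ \ge\ wde^{n-2}-2w^2d^{n-2}.$$

We now bound both $r_i$ from above. Let $\Phi$ be the ternary form of Lemma 5.2(3), with polar form $\langle\,,\rangle$. Put
$$\vartheta_1=(1,0,0),\qquad\vartheta_2=(M_{22},-M_{12},0),\qquad T_i=\langle\vartheta_i,(u_1,u_2,u_3)\rangle.$$
Each $T_i$ is a form of degree at most $e+2w$.

Let $y$ have type $i$, and let $\mathcal R=\mathcal O_{\mathbb P^n,y}/(F,W,u_4,\dots,u_n)$. The ring $\mathcal R/(u_3)$ has finite length $\operatorname{ord}_yW$. So $F,W,u_4,\dots,u_n,u_3$ is a regular sequence at $y$, and $u_3$ is not a zero divisor in $\mathcal R$.

Over $\mathcal R$, the vectors $\vartheta_1,\vartheta_2$ are isotropic, and $\langle\vartheta_1,\vartheta_2\rangle=-M_{12}^2$ is a unit. Let $\vartheta_3$ be the vector orthogonal to both with third coordinate $1$. Then $\Phi(\vartheta_3)$ is a unit, because the conic is smooth. Write $(u_1,u_2,u_3)=\alpha_1\vartheta_1+\alpha_2\vartheta_2+u_3\vartheta_3$. The relation $\Phi(u_1,u_2,u_3)=0$ becomes
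$$M_{12}^2\,\alpha_1\alpha_2=\Phi(\vartheta_3)\,u_3^2 .$$
Since $y$ has type $i$, the element $\alpha_i$ is a unit. So $T_i=-M_{12}^2\alpha_{3-i}$ is a unit times $u_3^2$. Thus $y$ is an isolated point of $Z(F,W,T_i,u_4,\dots,u_n)$, of length $2\operatorname{ord}_yW$. By Bézout,
$$r_i\ \le\ \tfrac12\,dw\,(e+2w)\,e^{n-3}\qquad(i=1,2).$$

Together these estimates give $r=\frac12we^{n-1}+O(w^2e^{n-2})$. As $w$ is small and $r\le\lambda e^{n-1}$, we get $w=O(1)$. The formula for $N$ follows from Lemma 3.2(2). ∎

### 5.2 Forms through the nodes

Until the end of Section 6.3 we assume that $a=0$. Then $M$ is a quadratic form $Q$ on $V^*$, and
$$Q(\nabla F)=cF\qquad\text{for some }c\in S_{e-1}.$$
By Lemma 3.2(3), $\gamma(\tilde X)$ is the quadric $Z(Q)$, and $Q$ is irreducible. Let $\beta:V^*\to V$ be the linear map given by the polar form of $Q$.

**Lemma 5.4.** *The map $\beta$ has rank at least $n$, and $c$ vanishes at no node. In particular, $F$, $\nabla F$ and $c$ have no common zero in $\mathbb P^n$.*

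*Proof.* The restriction of $Q$ to $\nu^\perp$ is nonzero, so it is an equation of $\gamma(E_\nu)$. It is therefore nondegenerate, which bounds the rank. The derivative of $\nabla F$ at $\nu$ has image $\nu^\perp$. So $Q(\nabla F)$ vanishes to order exactly $2$ at $\nu$, as does $F$. ∎

**Proposition 5.5.** *The space $I_e$ is spanned by $u_0,\dots,u_n$, and $I_j=0$ for $j<e$.*

*Proof.* Let $G\in I_e$. By Proposition 4.6(2) we have $BG=A(\nabla F)$ on $\tilde X$, where $B\in S_b$ and $A\in H^0(\mathcal T(b))$ are not both zero and $b$ is small. Lemma 4.3(3) shows that $B\ne0$. We cancel common factors, and claim that then $b=0$.

Suppose that $R$ is an irreducible factor of $B$. Then $A_x\ne0$ at a general point $x$ of $Z(R)$. By Lemma 5.4, $Z(Q)$ is either smooth or a cone over a smooth quadric of dimension $n-2\ge2$. So the $x$ for which $Q|_{x^\perp}$ is reducible form a set of codimension at least $2$. Hence, for general $x\in Z(R)$, the forms $A_x$ and $Q$ have no common zero on a general line of $\mathbb P(x^\perp)$.

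Put $A_i=A(\theta_i)$. It follows that, in general coordinates, the resultant
$$R'=M'(A_2,-A_1,0,\dots,0)\in S_{2b+4}$$
is coprime to $R$. On the zero scheme of $R$ in $\tilde C$ we have $A_1u_1+A_2u_2=0$ and $M'(u_1,u_2,0,\dots,0)=0$. These equations imply $R'u_1^2=R'u_2^2=0$, so $R'$ vanishes on that scheme by Lemma 5.2(1). Lemma 3.7 now gives
$$\deg R\cdot de^{n-2}\ \le\ 2\deg R\cdot(2b+4)\,d^{n-2}.$$
This is false, as $b$ is small. So $b=0$, and $G$ is a linear combination of the $u_i$.

Finally, suppose that $0\neq G\in I_{e-1}$. The $n+1$ forms $x_iG$ are independent, so they span $I_e$. Then $G$ divides every $u_i$, and $X$ is singular along $Z(F,G)$. This is impossible. ∎

## 6 Hypersurfaces with a quadric as dual variety

It remains to solve the equation $Q(\nabla F)=cF$. The method is to produce elements of $I_e$ by differentiation, and then to apply Proposition 5.5.

### 6.1 The appearance of Frobenius

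**Lemma 6.1.** *Let $Y\in V\otimes S_{e-1}$ satisfy $\sum Y_iu_i\in(F)$. Then $Y=hx$ for some form $h$.*

*Proof.* Differentiating $\sum Y_iu_i$ at a node $\nu$ shows that $Y(\nu)$ is in the kernel of the Hessian of $F$, which is the line $\nu$. So the entries of $x\wedge Y$ lie in $I_e$. By Proposition 5.5, we have $x\wedge Y=\sum_l\alpha_lu_l$ with $\alpha_l\in\bigwedge^2V$.

It follows that $\sum_l(x\wedge\alpha_l)u_l=0$. Applying Lemma 4.3(3) to each entry, we find $\omega\in\bigwedge^3V$ with $x\wedge\alpha_l=x_l\,\omega$ for all $l$. Then $x\wedge\omega=0$ for all $x$, so $\omega=0$, and every $\alpha_l$ is zero. Thus $x\wedge Y=0$. ∎

**Proposition 6.2.** *Put $\phi=\beta\nabla F$ and $z=\phi-cx$. Then $p>0$, and $z$ is a nonzero vector of $p$-th powers. In particular, $p$ divides $e$ and $\sum x_iu_i=F$.*

*Proof.* Differentiating $Q(\nabla F)=cF$ gives $\sum_i(\partial_j\phi_i)u_i=cu_j+F\,\partial_jc$. By Lemma 6.1 there are forms $h_j$ with $\partial_j\phi_i=c\,\delta_{ij}+h_jx_i$. Hence $\mathrm dz_i=x_i\zeta$ for all $i$, where $\zeta=\sum h_j\,\mathrm dx_j-\mathrm dc$.

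Applying $\mathrm d$ once more gives $\mathrm dx_i\wedge\zeta+x_i\,\mathrm d\zeta=0$. Therefore $(x_j\,\mathrm dx_i-x_i\,\mathrm dx_j)\wedge\zeta=0$ for all $i,j$. The $1$-forms in parentheses generically span a space of dimension $n\ge2$. So $\zeta=0$ and $\mathrm dz=0$.

At a node we have $z=-cx\ne0$. Thus $z$ is nonzero and of positive degree $e$, and the claims follow. ∎

We write $z=v^{[q]}$, with $q=p^m$ as large as possible. Then $\partial_jv\ne0$ for some $j$.

### 6.2 The nondegenerate case

**Proposition 6.3.** *If $\beta$ is invertible, then $p$ is odd, $e=q$, and $X$ is projectively equivalent to $X_q^+$ or $X_q^-$.*

*Proof.* For $p=2$, the polar form is alternating on a space of odd dimension, and so is degenerate. Hence $p$ is odd. Choose coordinates with $Q=\frac12\sum\xi_i^2$, and put $\Psi=x\cdot x=\sum x_i^2$. Then
$$\nabla F=z+cx,\qquad F=x\cdot z+c\Psi.$$
The equation $Q(\nabla F)=cF$ becomes $(v\cdot v)^q=c^2\Psi$. As $\Psi$ is irreducible and $q$ is odd, unique factorization gives a form $s$ with
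$$v\cdot v=\Psi s^2,\qquad c=-s^q\,\Psi^{(q-1)/2}.$$
By Lemma 5.4, $s$ and $\Psi$ vanish at no node. Moreover $v$ has no zero in $\mathbb P^n$, since $c$, $\nabla F$ and $F$ would all vanish there.

Differentiating gives $v\cdot\partial_jv=x_js^2+\Psi s\,\partial_js$. Raise this to the $q$-th power, and use that $z=s^q\Psi^{(q-1)/2}x$ at the nodes. We find that
$$G_j=(x_js)^q+(\Psi\,\partial_js)^q-\Psi^{(q-1)/2}\ x\cdot(\partial_jv)^{[q]}$$
lies in $I_e$.

Suppose that $\Psi$ divides $s$. Then $G_j/\Psi\in I_{e-2}$, so $G_j=0$. Put $b=(\partial_jv)^{[q]}$. Differentiating the identity $G_j=0$ gives $\Psi\, b=(x\cdot b)\,x$. The entries of $b$ are $p$-th powers and $x_1/x_0$ is not, so $b=0$. This holds for every $j$, contrary to the choice of $q$.

So $\Psi$ does not divide $s$. By Proposition 5.5 we can write $G_j=\sum_i\alpha_{ji}^qu_i$ with $\alpha_{ji}\in k$. Reducing modulo $\Psi$ and taking $q$-th roots gives
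$$x_js\equiv\sum_i\alpha_{ji}v_i\pmod\Psi.$$
The left-hand sides are linearly independent, so the matrix $(\alpha_{ji})$ is invertible. Hence $v$ vanishes on $Z(\Psi,s)$. This set must be empty, so $s$ is a constant and $e=q$.

Rescale $F$ so that $s=1$. Then $v$ is a linear isometry of $\Psi$. The bijective $q$-semilinear map $\varphi(x)=v(x)^{[q]}$ satisfies $\Psi(\varphi x)=\Psi(x)^q$, and
$$2F=\langle x,\varphi x\rangle-2\Psi^{(q+1)/2}.$$
In a basis of vectors fixed by $\varphi$, the form $\Psi$ has coefficients in $\mathbb F_q$, and $2F=F_\Psi$. ∎

### 6.3 The degenerate case

Now let $\beta$ have rank $n$. Choose coordinates $x=(x_0,x')$ such that its kernel is $k\varepsilon_0$ and
$$Q=\kappa\,\xi_0^2+Q'(\xi_1,\dots,\xi_n),\qquad\kappa\in\{0,1\}.$$
Here $Q'$ is nondegenerate, and $\kappa=1$ can occur only if $p=2$. The image of $\beta$ is the hyperplane $x_0=0$. Let $\Psi(x')$ be the quadratic form on it with $\Psi\circ\beta=Q'$, and let $\langle\,,\rangle$ be its polar form. We choose $x'$ so that $\Psi$ has coefficients in $\mathbb F_p$.

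We have $z_0=-cx_0$, so $v_0=x_0s$ for some form $s$. Then
$$c=-x_0^{q-1}s^q,\qquad \phi'=v'^{[q]}+cx',\qquad F=x_0u_0+\langle x',\phi'\rangle.\tag{6.4}$$
By Lemma 5.4, $x_0$ and $s$ vanish at no node. Define
$$T=x_0^{q-2}\,\Psi(x')\quad\text{if }\kappa=0,\qquad\quad T=\sum_{i=0}^{m-1}\Psi(x')^{2^i}x_0^{\,q-2^{i+1}}\quad\text{if }\kappa=1.$$

**Lemma 6.5.** *There is a form $g$ such that*
$$u_0=g^q+Ts^q,\qquad \Psi(v')+x_0sg+\kappa\big(g^2+s^2\Psi(x')\big)=0.$$

*Proof.* The equation $Q(\nabla F)=cF$ reads $\kappa u_0^2+\Psi(\phi')=cF$. Using (6.4), it becomes
$$\Psi(v')^q+\kappa u_0^2+v_0^q\,u_0=c^2\,\Psi(x').$$

If $\kappa=0$, this says that $\Psi(v')^q=v_0^q(Ts^q-u_0)$. So $v_0$ divides $\Psi(v')$, and we take $g=-\Psi(v')/v_0$.

If $\kappa=1$, then $p=2$ and $T^2+x_0^qT=\Psi(x')^q+x_0^{2q-2}\Psi(x')$. So $U=u_0+Ts^q$ satisfies
$$U^2+v_0^q\,U=\big(\Psi(v')+s^2\Psi(x')\big)^q.$$
Thus $U$ is both separable and purely inseparable over the field of $q$-th powers in $k(x_0,\dots,x_n)$. Hence $U=g^q$ for some form $g$. Taking $q$-th roots in the last equation gives the second identity. ∎

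**Proposition 6.6.** *If $\beta$ has rank $n$, then $p=2$, $e=q$, and $X$ is projectively equivalent to $X_q^+$ or $X_q^-$.*

*Proof.* Let $1\le j\le n$. Apply $\partial_j$ to the second identity of Lemma 6.5 and raise the result to the $q$-th power. At the nodes we have $v'^{[q]}=x_0^{q-1}s^qx'$ and $g^q=-Ts^q$. It follows that
$$G_j=x_0^{q-1}\big\langle x',(\partial_jv')^{[q]}\big\rangle+x_0^q\big((\partial_jg)^q-T\,(\partial_js)^q\big)+\kappa\,(s\,\partial_j\Psi)^q$$
lies in $I_e$.

Suppose that $x_0$ divides $\kappa s$. Then $G_j/x_0\in I_{e-1}$, so $G_j=0$. Differentiating this identity in the variables $x'$ gives
$$(\partial_jv')^{[q]}=x_0^{q-1}(\partial_js)^q\,x'.$$
As $x_2/x_1$ is not a $p$-th power, both sides vanish. So $\partial_jv=0$ for all $j\ge1$, and therefore $\partial_0v\ne0$. Euler's identity $x_0\,\partial_0v=(\deg v)\,v$ now shows that $x_0$ divides $v$. By (6.4) it then divides $F$, which is absurd.

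So $\kappa=1$, $p=2$, and $x_0$ does not divide $s$. The forms $\phi_1,\dots,\phi_n$ span the same space as $u_1,\dots,u_n$. By Proposition 5.5 we can therefore write $G_j=\alpha_{j0}^qu_0+\sum_{i\ge1}\alpha_{ji}^q\phi_i$. Modulo $x_0$ this reads
$$(s\,\partial_j\Psi)^q\equiv\alpha_{j0}^q\big(g^q+\Psi^{q/2}s^q\big)+\Big(\sum_{i\ge1}\alpha_{ji}v_i\Big)^q.$$
Since $\Psi$ is not a square, $\alpha_{j0}=0$, and $s\,\partial_j\Psi\equiv\sum_{i\ge1}\alpha_{ji}v_i$. The linear forms $\partial_j\Psi$ are independent, so $(\alpha_{ji})_{i,j\ge1}$ is invertible. Hence $v'$ vanishes on $Z(x_0,s)$. By Lemma 6.5 and (6.4), so do $g$, $c$, $\nabla F$ and $F$. Lemma 5.4 shows that this set is empty. So $s$ is a constant and $e=q$. We rescale $F$ so that $s=1$.

To find the normal form, consider $\tilde V=V\oplus k$, with coordinates $y=(x_0,x',\omega)$ and the nondegenerate quadratic form
$$\tilde\Psi=\Psi(x')+\omega^2+x_0\omega.$$
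By Lemma 6.5, the linear map $\tilde v(y)=(x_0,v',g+\omega)$ is an isometry. The $q$-semilinear map $\varphi(y)=\tilde v(y)^{[q]}$ is therefore bijective and satisfies $\tilde\Psi(\varphi y)=\tilde\Psi(y)^q$. It fixes $o=(0,0,1)$. Repeated squaring gives $\omega^q\equiv\omega x_0^{q-1}+T$ modulo $\tilde\Psi$. With the polar form of $\tilde\Psi$ on the left, we obtain
$$\langle y,\varphi y\rangle\ \equiv\ \langle x',v'^{[q]}\rangle+x_0g^q+x_0T\ =\ F\pmod{\tilde\Psi}.$$

The vectors fixed by $\varphi$ form a nondegenerate quadratic space over $\mathbb F_q$ of dimension $n+2$. Such a space is spanned by its isotropic vectors, so it contains an isotropic vector $o'$ with $\langle o,o'\rangle=1$. Complete $o',o$ by a basis of their orthogonal complement over $\mathbb F_q$.

In the resulting coordinates, $\varphi(y)=y^{[q]}$ and $o=(0,0,1)$. Moreover $\tilde\Psi=\Psi_1(x')+\omega^2+x_0\omega$ with $\Psi_1$ nondegenerate over $\mathbb F_q$. The new $(x_0,x')$ are coordinates on $V=\tilde V/ko$. The same computation gives $\langle y,\varphi y\rangle\equiv F_{\Psi_1}$. As $S$ injects into $S[\omega]/(\tilde\Psi)$, we conclude that $F=F_{\Psi_1}$. ∎

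### 6.4 Classification

We now drop Convention 4.1 and the assumption $a=0$.

**Theorem 6.7.** *For every $n\ge4$ there is a constant $K_n$ with the following property. Let $k$ be an algebraically closed field of characteristic $p\ge0$, with $n$ even if $p=2$. Let $X\subset\mathbb P^n_k$ be a nodal hypersurface of degree $e+1\ge2$ whose number of nodes satisfies*
$$N\ >\ \tfrac12e^n-\tfrac14e^{n-1}+K_n\,e^{n-2}.$$
*Then $p>0$, the integer $e$ is a power $q$ of $p$, and $X$ is projectively equivalent to $X_q^+$ or $X_q^-$.*

*Proof.* By Lemma 3.2(2),
$$0\ \le\ r\ <\ \tfrac32e^{n-1}-2K_ne^{n-2}.$$
In particular $e>K_n$. So for $K_n$ large, Convention 4.1 holds with $\lambda=\frac32$. Theorem 5.3 gives $r=(1+\frac a2)e^{n-1}+O(e^{n-2})$, with an implied constant that depends only on $n$. After enlarging $K_n$, this forces $a=0$. The theorem now follows from Lemma 5.4 and Propositions 6.3 and 6.6. ∎

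**Corollary 6.8.** *For every $n\ge4$ there is an integer $d_0(n)$ such that, over every field as in Theorem 6.7 and for all $d\ge d_0(n)$,*
$$\mu_n(d)\ \le\ \tfrac12\big((d-1)^n+(d-1)^{\lfloor n/2\rfloor}\big).$$
*Equality holds if and only if $d-1$ is a power $q$ of the characteristic. In that case $X_q^+$ is, up to projective equivalence, the only nodal hypersurface of degree $d$ with $\mu_n(d)$ nodes.*

*Proof.* Let $e=d-1>4K_n$. By Theorem 6.7, a nodal hypersurface of degree $d$ with at least $\frac12e^n$ nodes is projectively equivalent to $X_q^+$ or $X_q^-$, with $q=e$. Their nodes were counted in Proposition 3.4. ∎
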